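\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\roman*)}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
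\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\RG}{R\Gamma}
\newcommand{\sHom}{\mathcal{H}om}

\title[GAGA for algebraic stacks]{GAGA for cohomologically proper algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be an algebraic stack of finite type over $\C$ with affine diagonal. We prove that algebraic and analytic cohomology agree for all coherent sheaves on $X$ if and only if $X$ is cohomologically proper. For such $X$, we prove the Cartan--Serre finiteness theorem and Chow's theorem, and we show that a coherent analytic sheaf is algebraic exactly when it has moderate growth along arcs. The growth condition is automatic if the closed points have reductive stabilizers. The proofs rest on a characterization of cohomological properness in terms of the underlying topological stack.
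\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a proper scheme over $\C$. Serre's GAGA theorems \cite{GAGA}, \cite[Exp.~XII]{SGA1} say that a coherent sheaf on $X$ has the same cohomology as its analytification, and that every coherent sheaf on $X^{\an}$ is algebraic.

An algebraic stack with an affine stabilizer of positive dimension is never proper. The usual substitute turns Grothendieck's finiteness theorem into a definition: $X$ is \emph{cohomologically proper} if $\HH^i(X,F)$ is finite dimensional for every coherent sheaf $F$ and every $i$ \cite{HLP,AHL,KP}. Hall and Li \cite{HL} recently showed that this finiteness survives arbitrary, even non-noetherian, base change. It is natural to ask how much of the geometry of proper schemes follows from finiteness alone. Our first result says that finiteness is exactly what is needed for Serre's comparison theorem.

\begin{theorem}\label{thm:main}
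Let $X$ be an algebraic stack of finite type over $\C$ with affine diagonal. The following conditions are equivalent.
\begin{enumerate}
\item\label{m:cp} $X$ is cohomologically proper.
\item\label{m:gaga} The map $\HH^i(X,F)\to \HH^i(X^{\an},F^{\an})$ is bijective for every coherent $\Orb_X$-module $F$ and every $i$.
\item\label{m:cpt} The functors $\HH^i(X^{\an},-)$ commute with filtered colimits of complexes of sheaves of $\C$-vector spaces in degrees $\geq 0$.
\item\label{m:bc} Let $S$ be a quasi-projective scheme, $s\in S(\C)$, and $p\colon X\times S\to S$ the projection. For every bounded constructible complex $K$ on $X\times S$, the map $(Rp_*K)_s\to \RG(X^{\an}\times\{s\},K)$ is an equivalence.
\end{enumerate}
If they hold, then $\HH^i(X^{\an},\F)$ is finite dimensional for every coherent $\Orb_{X^{\an}}$-module $\F$ and every $i$.
\end{theorem}

The stack need not be a quotient or have a moduli space, and its stabilizers need not be reductive. Condition \ref{m:cpt} shows that finiteness of coherent cohomology depends only on the topological stack underlying $X^{\an}$.

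Serre's existence theorem does not extend verbatim: $B\mathbf{G}_a$ is cohomologically proper, and the character $\exp$ is not algebraic. The obstruction is a matter of growth. Suppose that a curve in $X$ is constant away from one point $c$. Any coherent analytic sheaf is then trivialized along the punctured curve. We call the sheaf \emph{moderate} if all these trivializations are meromorphic at $c$ (Definition \ref{def:moderate}).

\begin{theorem}\label{thm:existence}
Let $X$ satisfy the conditions of Theorem \ref{thm:main}.
\begin{enumerate}
\item\label{e:ext} Analytification induces isomorphisms $\Ext^i(F,G)\simeq\Ext^i(F^{\an},G^{\an})$ for all coherent $\Orb_X$-modules $F$, $G$ and all $i$.
\item\label{e:image} A coherent $\Orb_{X^{\an}}$-module is algebraizable if and only if it is moderate.
\item\label{e:chow} Coherent subquotients of algebraizable sheaves are algebraizable, and every closed analytic substack of $X^{\an}$ is algebraic.
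\end{enumerate}
\end{theorem}

The growth condition is often automatic.

\begin{corollary}\label{cor:reductive}
Let $X$ satisfy the conditions of Theorem \ref{thm:main}. Then $\Coh(X)\to\Coh(X^{\an})$ is an equivalence in each of the following cases.
\begin{enumerate}
\item The closed points of $X$ have reductive stabilizers (e.g., $X$ has a proper good moduli space).
\item There are projective morphisms $X\leftarrow X'\to X_0$, the first surjective, where $X_0$ is of finite type with affine diagonal and its closed points have reductive stabilizers.
\end{enumerate}
\end{corollary}

We work over the base $\Spec\C$ throughout. Relative and non-archimedean versions are not addressed.

\subsection{Methods}
GAGA for proper stacks is proved by passing to a proper cover by a scheme. No such cover exists in our situation. Nor can one argue one sheaf at a time (Example \ref{ex:serre}). We therefore pass through topology, and prove
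\[
\text{\ref{m:cp}}\Rightarrow\text{\ref{m:bc}}\Rightarrow\text{\ref{m:cpt}}\Rightarrow\text{\ref{m:gaga}}\Rightarrow\text{\ref{m:cp}}.
\]
Deligne's logarithmic de Rham complexes \cite{Deligne} convert coherent finiteness into base change for constructible sheaves. Base change at the boundary of a compactified atlas then shows that the cohomology of \emph{every} sheaf on $X^{\an}$ is a retract of its cohomology on a compact part of the \v{C}ech nerve. The compact operator argument of Cartan and Serre \cite{CS} now applies. Finally, since $\C$ is uncountable, the comparison theorem reduces to the direct image of a point. There it follows from Grothendieck's comparison theorem for de Rham cohomology \cite{GrodR}.

\subsection{Related results}
GAGA for proper stacks is treated in \cite{Lurie,Hall11,PY}. For $BG$ with $G$ connected reductive, it is \cite[Proposition 5.33]{HP}. Hall \cite{HallGAGA} gave a uniform proof of the GAGA theorems for proper algebraic spaces, based on finiteness and comparison at closed points; our reduction to points is in that spirit. Formal analogs for non-separated stacks are proved in \cite{GZB,AHR,HLP,AHL}. The local argument in Corollary \ref{cor:reductive} combines the slice theorem of \cite{AHR} with classical averaging on Stein spaces (cf.~\cite{Roberts}).

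Kinjo \cite{Kinjo} proved base change for constructible sheaves along good moduli morphisms. Two of our tools are Betti versions of ideas from the work of Drinfeld and Gaitsgory on $D$-modules \cite{DG}. One is the notion of a safe object. The other is the complex $\DR(\F)$, which plays the role of the de Rham complex of an induced $D$-module. Lemmas \ref{lem:bott} and \ref{lem:hodge} are variants of a computation going back to Bott \cite{Bott} (cf.~\cite{Totaro,KP}).

\subsection{Organization of the article}
We study condition \ref{m:cpt} in \S\ref{S:compact} and safe objects in \S\ref{S:safe}. The two implications involving base change occupy \S\ref{S:bc}. Theorem \ref{thm:main} is proved in \S\ref{S:comparison}, and the remaining results in \S\ref{S:alg}. Appendices \ref{A:sheaves} and \ref{A:log} contain the material we need on sheaves and on logarithmic connections.

\subsection{Conventions}
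From now on, a \emph{stack} is an algebraic stack of finite type over $\C$ with affine diagonal, and a \emph{scheme} is a separated scheme of finite type over $\C$. A morphism from an affine scheme to a stack is thus affine. A \emph{chart} is a smooth morphism from a scheme, and a \emph{cover} is a surjective chart. A projective morphism carries a relatively ample line bundle. A morphism is cohomologically proper if its higher direct images preserve coherence.

We write $\Sh(X)$ for the derived $\infty$-category of sheaves of $\C$-vector spaces on $X^{\an}$ (Appendix \ref{A:sheaves}). Functors between these categories are derived, and we drop $R$ and the superscript ``$\an$'' from their notation. For a locally closed subset $\Omega$, the extension by zero of the constant sheaf on $\Omega$ is $\C_\Omega$. Constructible means algebraically constructible.

We use the following form of \cite[Theorem 1.1]{AHR}, which we call the \emph{slice theorem}. Let $x$ be a $\C$-point of a stack $X$ and $H\subseteq\Aut(x)$ a reductive subgroup. Then there are a smooth affine morphism $[\Spec A/H]\to X$ and an $H$-fixed point over $x$ at which it induces the inclusion $H\subseteq\Aut(x)$. If $H=\Aut(x)$, then the morphism can be taken to be \'etale.

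\section{Cohomological compactness}\label{S:compact}
Let $X$ be a stack and $u\colon U\to X$ a cover with $U$ affine. The letter $J$ always denotes a non-empty finite set of positive integers, and $[m]=\{1,\dots,m\}$. Let $u_J\colon U_J\to X$ be the fiber product of copies of $U$ indexed by $J$. Each $U_J$ is affine.

Let $u_\sharp$ be the left adjoint of $u^*$, and let $\epsilon\colon\C\to\Lambda$ be the cofiber of the counit $u_\sharp\C\to\C$. The stalks of $u_\sharp\C$ compute the homology of the fibers of $u$. These are non-empty, so $\Lambda\in\Sh^{\leq-1}(X)$. Since $u_{J,\sharp}\C\simeq(u_\sharp\C)^{\otimes J}$, there is a fiber sequence
\begin{equation}\label{eq:join}
P_m:=\varinjlim_{J\subseteq[m]}u_{J,\sharp}\C\longrightarrow\C\xrightarrow{\ \epsilon^{\otimes m}\ }\Lambda^{\otimes m}.
\end{equation}
In particular, $\varinjlim_mP_m\simeq\C$. Also, if $K\in\Sh^{\geq0}(X)$, then the fiber of
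\begin{equation}\label{eq:cojoin}
K\longrightarrow\sHom(P_m,K)\simeq\varprojlim_{J\subseteq[m]}u_{J,*}u_J^*K
\end{equation}
lies in $\Sh^{\geq m}(X)$.

\begin{definition}
A \emph{bounded system} $B$ is a family of relatively compact open subsets $B_J\subseteq U_J^{\an}$, almost all empty, such that $B_J$ projects into $B_{J'}$ whenever $J'\subseteq J$. It is \emph{Stein} if every $B_J$ is Stein. We write $B\Subset B'$ if $\overline{B}_J\subseteq B'_J$ for all $J$.
\end{definition}

Bounded systems form a directed set. For every $B$ there is a Stein $B'$ with $B\Subset B'$: embed the $U_J$ in affine spaces and intersect with large balls, chosen by descending induction on $|J|$. Set
\[
P_B=\varinjlim_Ju_{J,\sharp}\C_{B_J},\qquad \RG(B,K)=R\!\Hom(P_B,K)\simeq\varprojlim_J\RG(B_J,K).
\]
Both may be computed over the subsets of $[m]$ for $m\gg0$. There are compatible maps $\pi_B\colon P_B\to\C$, and $\varinjlim_BP_B\simeq\C$.

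We also set $\RG(\overline{B},K)=\varprojlim_J\RG(\overline{B}_J,K)$. This is a finite limit of cohomologies of compact Hausdorff spaces. Hence $\HH^i(\overline{B},-)$ commutes with filtered colimits of uniformly bounded below objects.

We say that $X$ is \emph{cohomologically compact} if it satisfies Theorem \ref{thm:main}\ref{m:cpt}. The cohomology of bounded systems is then essentially constant.

\begin{proposition}\label{prop:constant}
Let $X$ be cohomologically compact, $K\in\Sh^{\geq0}(X)$, and $i\geq0$.
\begin{enumerate}
\item\label{c:inj} The map $\HH^i(X,K)\to\HH^i(B,K)$ is injective for all large $B$.
\item\label{c:ml} Given $B_0$, the groups $\HH^i(X,K)$ and $\HH^i(B_1,K)$ have the same image in $\HH^i(B_0,K)$ for all large $B_1$.
\item\label{c:qc} Every covering of $X^{\an}$ by open substacks has a finite subcovering.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tau=\tau^{\geq-i}$, so that $\HH^i(B,K)=\Hom(\tau P_B,K[i])$. Since $\varinjlim_B\tau P_B\simeq\C$, the class $1\in\HH^0(X,\C)$ lifts to a map $\sigma\colon\C\to\tau P_B$ for some $B$. This is a section of $\tau\pi_B$, which gives \ref{c:inj}. It also shows that the finitely many non-empty compact sets $\overline{B}_J$ cover $X^{\an}$, which gives \ref{c:qc}.

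For \ref{c:ml}: enlarge $B$ so that $B_0\Subset B$. Let $\theta\in\HH^0(B,\tau P_B)$ be the difference between the truncation map $P_B\to\tau P_B$ and $\sigma\pi_B$. Its image in
\[
\HH^0(\overline{B}_0,\C)=\varinjlim_{B_1}\HH^0(\overline{B}_0,\tau P_{B_1})
\]
is zero. So for large $B_1$ it vanishes in $\HH^0(B_0,\tau P_{B_1})$. This says that the natural map $P_{B_0}\to\tau P_{B_1}$ factors through $\pi_{B_0}$. Now apply $\Hom(-,K[i])$.
\end{proof}

\section{Safety}\label{S:safe}
The functor $\RG(X,-)$ on $\Sh(X)$ usually has infinite cohomological dimension, as it does for $X=B\mathbf{G}_m$. In this section, we isolate a class of objects for which this causes no harm.

\begin{definition}
An object of $\Sh(X)$ is \emph{safe} if it lies in the thick subcategory generated by the objects $g_!G$, where $g\colon W\to X$ is a morphism from an affine scheme and $G\in\Sh(W)$.
\end{definition}

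Safe objects form a tensor ideal, by the projection formula. They are preserved by $f_!$ whenever $f$ is representable by schemes. In particular, an object is safe if its restrictions to the strata of a finite stratification are safe.

\begin{lemma}\label{lem:nilpotent}
If $K$ is safe, then $\epsilon^{\otimes m}\otimes K$ is null for some $m$.
\end{lemma}
\begin{proof}
The objects with this property form a thick subcategory: if $m'$ and $m''$ work for the outer terms of a fiber sequence, then $m'+m''$ works for the middle term. For $K=g_!G$, it suffices that $g^*\epsilon^{\otimes m}\in\HH^0(W,g^*\Lambda^{\otimes m})$ vanishes. This group is zero for $m>2\dim W$.
\end{proof}

\begin{lemma}\label{lem:unipotent}
If all stabilizers of a stack $T$ are unipotent, then every object of $\Sh(T)$ is safe.
\end{lemma}
\begin{proof}
It suffices to treat the constant sheaf. By noetherian induction, we may replace $T$ by a non-empty open substack of $T_{\mathrm{red}}$. So we may assume that $T$ is a gerbe over an integral affine scheme $T_0$ \cite[Tag 06RC]{Stacks}. Shrinking $T_0$, we find a finite \'etale surjection $T_1\to T_0$ and a section $\sigma\colon T_1\to T'=T\times_{T_0}T_1$. The morphism $\sigma$ is smooth and its fibers are affine spaces. Thus $\C\simeq\sigma_\sharp\C$ is safe on $T'$. Its pushforward along the finite \'etale surjection $T'\to T$ has the constant sheaf as a summand.
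\end{proof}

\begin{proposition}\label{prop:safe}
Let $g\colon W\to X$ be a morphism from an affine scheme. If $G\in\Sh(W)$ is bounded constructible, then $g_*G$ is safe.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:generate}, we may assume that $W=V$ is smooth and connected and that $G=L$ is a local system. Factor $g$ as $V\xrightarrow{j}Y\xrightarrow{\pi}X$, with boundary $D=\bigcup D_i$, as in Lemma \ref{lem:compactify}. Since $\pi_*=\pi_!$, it suffices to prove that $j_*L$ is safe.

For a set of indices $I$, let $Y_I$ be the locus of points lying on $D_i$ precisely for $i\in I$. Let $t\colon T_I\to Y_I$ be the $\mathbf{G}_m^I$-torsor attached to the normal bundles of these $D_i$. On each chart, $j$ factors through the real oriented blow-up along the $D_i$, which is proper over the chart. The pushforward of $L$ to the blow-up is a local system. Over $Y_I$, the blow-up is $T_I/\mathbf{R}_{>0}^I$. All of this is compatible with smooth morphisms of charts. By proper base change, there is therefore a local system $L_I$ on $T_I$ with
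\[
(j_*L)|_{Y_I}\simeq t_!L_I[\,|I|\,].
\]
By Lemma \ref{lem:unipotent}, it remains to prove that $T_I$ has unipotent stabilizers.

A complex affine algebraic group without non-trivial elements of finite order is unipotent. So let $y\in Y_I(\C)$, and let $H\subseteq\Aut(y)$ be a finite subgroup acting trivially on the normal lines to the $D_i$. We must show that $H$ is trivial. The slice theorem gives a smooth affine morphism $[W'/H]\to Y$ and a fixed point $w\in W'$ over $y$. The fixed locus $W'^H$ is smooth, with tangent space $(T_wW')^H$ at $w$. This space surjects onto each normal line, so $W'^H$ is not contained in the preimage of $D$. Hence some fixed point maps into the scheme $V$. As $[W'/H]\to Y$ is representable, $H$ is trivial.
\end{proof}

\section{Base change}\label{S:bc}
We first pass from constructible sheaves to arbitrary sheaves.

\begin{proposition}\label{prop:bc-compact}
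If $X$ satisfies Theorem \ref{thm:main}\ref{m:bc}, then it is cohomologically compact.
\end{proposition}
\begin{proof}
Let $g\colon W\to X$ be a morphism from an affine scheme, and let $G\in\Sh(W)$ be bounded constructible. We claim that
\begin{equation}\label{eq:exhaust}
\varinjlim_\Omega\RG(X,g_!(G\otimes\C_\Omega))\simeq\RG(X,g_!G),
\end{equation}
where $\Omega$ runs over the relatively compact open subsets of $W^{\an}$. Choose a projective compactification $W\subseteq S$ with boundary $\partial$. Let $\gamma\colon W\to X\times S$ be the induced map and set $K=\gamma_!G$. This is bounded constructible and vanishes on $X\times\partial$. By hypothesis, $p_*K$ vanishes on $\partial$. Since $X\times S\to X$ is proper,
\[
\RG(X,g_!(G\otimes\C_{W\smallsetminus\Omega}))\simeq\RG(X\times(S\smallsetminus\Omega),K).
\]
The sets $S\smallsetminus\Omega$ are a fundamental system of closed neighborhoods of $\partial$. So the colimit over $\Omega$ can be computed with open neighborhoods $N$ of $\partial$. It is $\varinjlim_N\RG(N,p_*K)\simeq\RG(\partial,p_*K)\simeq0$. This proves \eqref{eq:exhaust}.

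Now fix $i$, take $r\geq i+2$, and let $e\colon\C\to\Sigma=\sHom(P_r,\C)$ be the map \eqref{eq:cojoin}. Its fiber lies in degrees $\geq r$, and the tensor product is $t$-exact. Hence
\begin{equation}\label{eq:sigma}
\HH^i(X,K)\simeq\HH^i(X,K\otimes\Sigma)\quad\text{for all }K\in\Sh^{\geq0}(X).
\end{equation}
The object $\Sigma$ is bounded constructible, and it is safe by Proposition \ref{prop:safe}. By Lemma \ref{lem:nilpotent} and \eqref{eq:join}, $e$ lifts to a map $\C\to P_m\otimes\Sigma$ for some $m$. Now $P_m\otimes\Sigma$ is the finite colimit of the $u_{J,\sharp}u_J^*\Sigma$, and \eqref{eq:exhaust} applies to each of these. It follows that $e$ lifts to a map
\[
\alpha\colon\C\to P_B\otimes\Sigma
\]
for some bounded system $B$.

Let $K\in\Sh^{\geq0}(X)$. Sending $\phi\colon P_B\to K[i]$ to $(\phi\otimes\Sigma)\circ\alpha$ defines the last of the natural maps
\[
\HH^i(X,K)\to\HH^i(\overline{B},K)\to\HH^i(B,K)\to\HH^i(X,K\otimes\Sigma).
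\]
Their composition is the isomorphism \eqref{eq:sigma}. Thus $\HH^i(X,-)$ is a retract of $\HH^i(\overline{B},-)$ on $\Sh^{\geq0}(X)$, and so it commutes with filtered colimits.
\end{proof}

The next lemma is a special case of \cite[Theorem 5.3]{HL} and of \cite[Proposition 2.4.7]{HLP}.

\begin{lemma}\label{lem:cp-bc}
If $X$ is cohomologically proper, then so is $X\times S\to S$ for every scheme $S$.
\end{lemma}
\begin{proof}
We may assume that $S=\Spec A$. Quasi-coherent sheaves on $X$ have bounded cohomological dimension \cite[Theorem 1.4.2]{DG}. Every coherent sheaf on $X\times S$ is a quotient of $F\otimes_\C A$ for some coherent $F$ on $X$. Now use descending induction on the cohomological degree.
\end{proof}

\begin{proposition}\label{prop:cp-bc}
If $X$ is cohomologically proper, then it satisfies Theorem \ref{thm:main}\ref{m:bc}.
\end{proposition}
\begin{proof}
\emph{Step 1: reductions.} Extending by zero, we may assume that $S$ is projective. Both sides of the base change map are exact and left $t$-exact functors of $K$. Apply \eqref{eq:cojoin} to an affine cover of $X\times S$, and then Lemma \ref{lem:generate}. This reduces us to $K=g_*L$, where $V$ is a smooth connected affine scheme, $L$ is a local system on $V$, and the image of $g\colon V\to X\times S$ either lies in $X\times\{s\}$ or misses it. In the first case, both sides are $\RG(V,L)$. So assume that we are in the second.

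Choose a smooth projective compactification $\bar\jmath\colon V\to\overline{V}$ such that $V\to S$ extends to $\overline{V}$, the boundary $E$ has simple normal crossings, and the reduced fiber over $s$ is a divisor $E'\subseteq E$. Apply Lemma \ref{lem:compactify} to $V\to X\times\overline{V}$. We obtain $j\colon V\to Y$, with boundary $D$, and a morphism $q\colon Y\to\overline{V}$ with $qj=\bar\jmath$. By Lemma \ref{lem:cp-bc}, $q$ is cohomologically proper. Also $q^{-1}(E)\subseteq D$, so $D'=q^{-1}(E')_{\mathrm{red}}$ is a union of components of $D$.

The morphisms $\overline{V}\to S$ and $Y\to X\times S$ are proper. So the base change map is $q^*\colon\RG(E',\bar\jmath_*L)\to\RG(D',j_*L)$. Since $\RG(\overline{V},\bar\jmath_*L)\simeq\RG(Y,j_*L)$, it suffices to prove that the cone $\Theta$ of
\[
q^*\colon\RG(\overline{V},\bar\jmath_*L\otimes\C_{\overline{V}\smallsetminus E'})\to\RG(Y,j_*L\otimes\C_{Y\smallsetminus D'})
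\]
vanishes.

\emph{Step 2: algebraic models for $\Theta$.} Let $\Lc$ be a vector bundle on $\overline{V}$ with an integrable connection that has logarithmic poles along $E$ and local system $L$ \cite[II.5.4]{Deligne}. For integers $a$ and $b$, set
\[
\Lc_{a,b}=\Lc(aE-bE'),\qquad\M_{a,b}=(q^*\Lc_{a,b})(aD).
\]
Let $W_\bullet$ be the \v{C}ech nerve of an affine cover of $Y$. On each $W_n$, the bundle $\M_{a,b}$ has an integrable connection with logarithmic poles along $D$. Let $\Theta_{a,b}$ be the cone of the map on algebraic hypercohomology
\[
\RG(\overline{V},\Omega^\bullet_{\overline{V}}(\log E)\otimes\Lc_{a,b})\to\Tot_n\RG(W_n,\Omega^\bullet_{W_n}(\log D)\otimes\M_{a,b}).
\]

Increasing $a$ lowers the eigenvalues of all residues by positive integers. Increasing $b$ raises those along $E'$ and $D'$, and fixes the others. The eigenvalues that occur on $W_n$ already occur on $W_0$. So for $a\gg0$, and $b$ large relative to $a$, all these connections are adapted to $E'$ or $D'$ in the sense of Appendix \ref{A:log}. They also satisfy the hypothesis of Lemma \ref{lem:deligne}\ref{d:global}: compactify $W_n$ so that its map to $\overline{V}$ extends. By that lemma,
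\begin{equation}\label{eq:theta}
\Theta_{a,b}\simeq\Theta\quad\text{for $a\gg0$ and $b$ large relative to $a$,}
\end{equation}
compatibly with the maps $\Theta_{a,b}\to\Theta_{a',b}$ for $a\leq a'$.

\emph{Step 3: coherence.} Let $q_n\colon W_n\to\overline{V}$ be the induced affine morphisms. Let $Q^k_a$ be the cone of the map of complexes of quasi-coherent sheaves
\[
\Omega^k_{\overline{V}}(\log E)\otimes\Lc_{a,0}\to q_{\bullet,*}(\Omega^k_{W_\bullet}(\log D)\otimes\M_{a,0}).
\]
Its cohomology sheaves are coherent, by Lemma \ref{lem:hodge}. The colimit of this map over $a$ is the exact functor $\bar\jmath_*$ applied to the \v{C}ech resolution of $\Omega^k_V\otimes\Lc$ for the cover $W_0\times_YV\to V$ (Lemma \ref{lem:descent}). So $\varinjlim_aQ^k_a\simeq0$. Coherence now implies that, for fixed $k$, $m$ and $a$,
\begin{equation}\label{eq:indzero}
\mathcal{H}^m(Q^k_a)\to\mathcal{H}^m(Q^k_{a'})\quad\text{is zero for }a'\gg a.
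\end{equation}

By the projection formula, the Hodge filtration on $\Theta_{a,b}$ has graded pieces $\RG(\overline{V},Q^k_a(-bE'))[-k]$. Thus $\HH^i(\Theta_{a,b})$ has a filtration, functorial in $a$, whose graded pieces are subquotients of the groups
\[
\HH^l(\overline{V},\mathcal{H}^m(Q^k_a)(-bE')),\qquad k+l+m=i,\quad k,l\geq0,\quad m\geq-1.
\]
The length of this filtration is bounded in terms of $i$. Applying \eqref{eq:indzero} that many times, we find for each $a$ an $a'$ such that $\HH^i(\Theta_{a,b})\to\HH^i(\Theta_{a',b})$ is zero for \emph{all} $b$. Take $a$ large, and then $b$ large relative to $a$ and $a'$. By \eqref{eq:theta}, the identity of $\HH^i(\Theta)$ is zero.
\end{proof}

\section{Finiteness and comparison}\label{S:comparison}
We now return to coherent sheaves. The link is Proposition \ref{prop:DR}, which computes $\RG(X^{\an},\F)$ as the cohomology of an object $\DR(\F)\in\Sh^{\geq0}(X)$.

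\begin{proposition}\label{prop:finite}
Let $X$ be cohomologically compact and let $\F=\varinjlim_\lambda\F_\lambda$ be a filtered colimit of coherent $\Orb_{X^{\an}}$-modules. Then each $\HH^i(X^{\an},\F_\lambda)$ is finite dimensional, and $\HH^i(X^{\an},\F)$ is their colimit.
\end{proposition}
\begin{proof}
The second claim holds because $\DR$ commutes with filtered colimits. For the first, let $\F$ be coherent and set $K=\DR(\F)$. If $B$ is a Stein bounded system, then Cartan's Theorem B shows that $\RG(B,K)$ is computed by a complex $C^\bullet(B)$ of Fr\'echet spaces with
\[
C^n(B)=\bigoplus_{|J|-1+k=n}\Gamma(B_J,\Omega^k_{U_J/X}\otimes\F).
\]
Let $Z(B)$ be its space of $i$-cocycles. Choose Stein bounded systems $B_0\subseteq B_1\Subset B_2$, with $B_0$ as in Proposition \ref{prop:constant}\ref{c:inj} and $B_1$ as in Proposition \ref{prop:constant}\ref{c:ml}. Consider the Fr\'echet space
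\[
N=\{(z,c)\in Z(B_1)\times C^{i-1}(B_0): z|_{B_0}=dc\}.
\]
By the choice of $B_1$, the sum of restriction and projection
\[
Z(B_2)\oplus N\to Z(B_1)
\]
is surjective. The restriction is a compact operator, by Montel's theorem. A compact perturbation of a surjection of Fr\'echet spaces has finite dimensional cokernel, by Schwartz's theorem (see \cite{CS}). So the image of $N$ has finite codimension in $Z(B_1)$. That is, $\HH^i(B_1,K)\to\HH^i(B_0,K)$ has finite rank. Its image is isomorphic to $\HH^i(X,K)\simeq\HH^i(X^{\an},\F)$.
\end{proof}

Let $x\colon V=\Spec\C\to X$ be a point, and factor it as $V\xrightarrow{j}Y\xrightarrow{\pi}X$ with boundary $D$, as in Lemma \ref{lem:compactify}. Write $\Orb_x$ for the quasi-coherent sheaf $x_*\Orb_V$. The morphisms $x$ and $j$ are affine, so GAGA for $\pi$ gives
\begin{equation}\label{eq:point}
\Orb_x^{\an}\simeq R\pi_*\Orb_{Y^{\an}}(*D).
\end{equation}

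\begin{lemma}\label{lem:point}
For any stack $X$ and $x\in X(\C)$, the map $\C\simeq\RG(X,\Orb_x)\to\RG(X^{\an},\Orb_x^{\an})$ is an equivalence.
\end{lemma}
\begin{proof}
Let $W\to Y$ be a chart. Since $Y\smallsetminus D=\Spec\C$, we have $\Omega^\bullet_{W/Y}(*D)=\Omega^\bullet_W(*D)$. So $\DR(\Orb_{Y^{\an}}(*D))\simeq j_*\C$ by \cite[Theorem 2]{GrodR}. By \eqref{eq:point} and Proposition \ref{prop:DR}, $\RG(X^{\an},\Orb_x^{\an})\simeq\RG(V,\C)\simeq\C$, generated by the section $1$.
\end{proof}

\begin{proposition}\label{prop:compare}
If $X$ is cohomologically compact, then $\RG(X,F)\simeq\RG(X^{\an},F^{\an})$ for every quasi-coherent $\Orb_X$-module $F$.
\end{proposition}
\begin{proof}
Let $\Phi(F)$ be the cone of the comparison map. It lies in degrees $\geq-1$. By Proposition \ref{prop:finite}, the functors $\HH^i\Phi$ commute with filtered colimits, and take coherent sheaves to spaces of countable dimension.

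Write $U=\Spec A$. We claim that $\Phi(u_*M)\simeq0$ for every $A$-module $M$. It suffices to treat $M=A/\mathfrak p$ with $\mathfrak p$ prime. By noetherian induction, we may assume the claim for all larger primes. If $\mathfrak p$ is maximal, use Lemma \ref{lem:point}. Otherwise, note that $\Phi(u_*(M/aM))\simeq0$ for each $a\notin\mathfrak p$. So $\HH^i\Phi(u_*M)$ is a vector space over the fraction field of $A/\mathfrak p$, which has uncountable dimension over $\C$. But $u_*M$ is a countable increasing union of coherent sheaves, so $\HH^i\Phi(u_*M)$ has countable dimension. It must be zero.

Any $F$ embeds in $u_*u^*F$. If $F'$ is the quotient, then $\Phi(F)\simeq\Phi(F')[-1]$. Iterating, we see that $\Phi(F)$ lies in arbitrarily high degrees, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications \ref{m:cp}$\Rightarrow$\ref{m:bc}$\Rightarrow$\ref{m:cpt}$\Rightarrow$\ref{m:gaga} are Propositions \ref{prop:cp-bc}, \ref{prop:bc-compact} and \ref{prop:compare}. The final claim is Proposition \ref{prop:finite}.

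For \ref{m:gaga}$\Rightarrow$\ref{m:cp}: the group $\HH^i(X,F)$ has countable dimension. It is also the cokernel of a continuous linear map $d\colon C\to Z$ of Fr\'echet spaces, since $\RG(X^{\an},F^{\an})$ is computed by the analytic \v{C}ech complex of $u$. By Baire's theorem, $dC+Z'$ is non-meager in $Z$ for some finite dimensional subspace $Z'$. By the open mapping theorem, $dC+Z'=Z$.
\end{proof}

\begin{example}
Any stack $X$ with finitely many points satisfies the conditions of Theorem \ref{thm:main}. We check \ref{m:bc}. Stratify $X$ by its residual gerbes, and apply \eqref{eq:cojoin} to the covers $S\to B\!\Aut(x)\times S$. This reduces us to $K=(x\times\mathrm{id})_*G$, with $G$ constructible on $S$. Then $K\simeq x_*\C\boxtimes G$ by the K\"unneth formula, and both sides of the base change map are $G_s$.

Thus, if a linear algebraic group acts on a scheme with finitely many orbits, then the algebraic and holomorphic equivariant cohomology groups of any equivariant coherent sheaf agree and are finite dimensional.
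\end{example}

\begin{example}\label{ex:serre}
Finiteness for a single sheaf does not give comparison for that sheaf. Serre's example is the universal vector extension $X$ of an elliptic curve. Here $\RG(X,\Orb_X)\simeq\C$, while $X^{\an}\simeq\C^\times\times\C^\times$.
\end{example}

\section{Algebraization}\label{S:alg}
\begin{definition}\label{def:moderate}
An \emph{arc} in $X$ based at $x\in X(\C)$ consists of a smooth connected affine curve $C$, a point $c\in C(\C)$, a morphism $\phi\colon C\to X$, and an isomorphism between $\phi|_{C\smallsetminus c}$ and the constant morphism $x$. All of these data are algebraic.

Let $\F$ be a coherent $\Orb_{X^{\an}}$-module. Each vector in the fiber $x^*\F$ determines a section of $\phi^*\F$ over $(C\smallsetminus c)^{\an}$. We say that $\F$ is \emph{moderate along the arc} if each of these sections extends to a section of $(\phi^*\F)(nc)$ for some $n$. It is \emph{moderate} if it is moderate along every arc.
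\end{definition}

Algebraizable sheaves are moderate. Moderate sheaves are stable under tensor products and under pullback along morphisms of stacks. If $\F\to\G$ is surjective at $\phi(c)$, then it is also surjective at $x$. So if $\F$ is moderate along the arc, then $\G$ is too. In particular, quotients of moderate sheaves are moderate.

\begin{example}
Let $X=BG$. A morphism $C\smallsetminus c\to G$ defines an arc with $\phi$ constant. A holomorphic representation of $G$ is moderate along this arc if and only if its matrix coefficients pull back to functions that are meromorphic at $c$. So the character $\exp$ of $\mathbf{G}_a$ is not moderate.
\end{example}

If $X$ is smooth and connected, we say that a property holds \emph{generically} on $X^{\an}$ if it holds outside a proper closed analytic substack. Such a substack is nowhere dense. The following lemma is our source of algebraic sheaves.

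\begin{lemma}\label{lem:key}
Let $X$ be smooth, connected and cohomologically compact. Let $\F$ be a coherent $\Orb_{X^{\an}}$-module that is either moderate or a subsheaf of an algebraizable sheaf. Then there are a coherent $\Orb_X$-module $G$ and a generically surjective map $G^{\an}\to\F$.
\end{lemma}
\begin{proof}
Call $x\in X(\C)$ \emph{good} if $\F$ is locally free at $x$ and moderate along all arcs based at $x$. Generically, points are good. This is clear if $\F$ is moderate. If $\F\subseteq F^{\an}$, suppose that $F^{\an}$ and $F^{\an}/\F$ are locally free at $x$. For an arc based at $x$, the map $\phi^*\F\to\phi^*F^{\an}$ is injective away from $c$. It thus has a meromorphic left inverse near $c$, and $x$ is good.

Choose a chart $v\colon W=\Spec A\to X$ with an \'etale map $(t_1,\dots,t_d)\colon W\to\A^d$. For a finitely generated $A$-module $M$, set
\[
\Psi^i(M)=\HH^i(X^{\an},(v_*M)^{\an}\otimes^L\F).
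\]
Since $X$ is smooth, the derived tensor product is bounded. Its cohomology sheaves are countable filtered colimits of coherent sheaves. So $\Psi^i(M)$ has countable dimension, by Proposition \ref{prop:finite}.

\emph{Step 1: $\Psi^0(A)\to\Psi^0(\kappa(w))$ is surjective for some $w\in W(\C)$ with good image.} The good points of $W$ map onto a set containing a polydisc in $\A^d$. We choose a point $(\lambda_1,\dots,\lambda_d)$ of this polydisc one coordinate at a time. Set $M_k=A/(t_1-\lambda_1,\dots,t_k-\lambda_k)$. The operator $t_{k+1}$ has only countably many eigenvalues on $\Psi^1(M_k)$, and we let $\lambda_{k+1}$ avoid them. The exact sequence
\[
\Psi^0(M_k)\to\Psi^0(M_{k+1})\to\Psi^1(M_k)\xrightarrow{t_{k+1}-\lambda_{k+1}}\Psi^1(M_k)
\]
shows that its first map is surjective. So $\Psi^0(A)\to\Psi^0(M_d)$ is surjective. Finally, $M_d$ has a summand $\kappa(w)$ such that $x=v(w)$ is good.

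\emph{Step 2: the evaluation map $\Psi^0(\kappa(w))\to x^*\F$ is surjective.} Here evaluation is induced by the counit $x^*\Orb_x\to\C$. We use the notation of \eqref{eq:point}. As $\F$ is locally free at $x$, the coherent sheaves $L_k\pi^*\F$ with $k>0$ are supported on $D$. The projection formula therefore gives
\[
\Psi^0(\kappa(w))\simeq\HH^0(Y^{\an},(\pi^*\F)(*D)),
\]
and evaluation becomes restriction to the open point $V$. We must show that each $e\in x^*\F$, viewed as a section of $\pi^*\F$ over $V$, is meromorphic along $D$.

This is local on a chart of $Y$. Choose algebraic \'etale coordinates $z_1,\dots,z_n$ in which $D$ is defined by $f=z_1\cdots z_r$. Since $\pi^*\F$ is locally free away from $D$, on a small polydisc some power of $f$ factors as $\pi^*\F\to\Orb^{\oplus N}\to\pi^*\F$. It thus suffices to prove that each coordinate $h$ of the image of $e$ in $\Orb^{\oplus N}$ is meromorphic.

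Fix $i\leq r$ and write $h=\sum_{k\in\Z}h_k(z')z_i^k$, where $z'$ denotes the other coordinates. Fixing $z'$, with $z_l\neq0$ for all $l\leq r$ other than $i$, gives an arc in $X$ based at $x$. As $x$ is good, $h_k(z')=0$ for all $k$ below some bound depending on $z'$. By Baire's theorem and the identity theorem, there is a bound independent of $z'$. This holds for each $i\leq r$, so $h$ is meromorphic.

\emph{Step 3: conclusion.} The sheaf $v_*A$ is flat, and is the union of its coherent subsheaves. By Steps 1 and 2 and Proposition \ref{prop:finite}, each $e\in x^*\F$ is the evaluation of a global section of $F^{\an}\otimes\F$, for some coherent $F\subseteq v_*A$. This section defines a map $(F^\vee)^{\an}\to\F$. The counit $v^*v_*A\to A$ restricts to a section of $v^*F^\vee$, whose image in $v^*\F$ has value $e$ at $w$. Summing over a basis of $x^*\F$, we obtain a map $G^{\an}\to\F$ that is surjective at $x$, and hence generically.
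\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Analytification commutes with $\mathcal{E}xt$ sheaves. So \ref{e:ext} follows from Theorem \ref{thm:main} and the local-to-global spectral sequence. In particular, algebraizable sheaves are closed under kernels, cokernels and extensions. Since quotients of moderate sheaves are moderate, \ref{e:chow} follows from \ref{e:ext} and \ref{e:image}.

For \ref{e:image}: let $\F$ be moderate. We show that it is algebraizable by induction on the minimal dimension of a cover of $X$. Closed substacks of $X$ are cohomologically proper, and the nowhere dense ones have covers of smaller dimension. So we may assume:
\begin{quote}
$(*)$ a moderate sheaf is algebraizable if it is annihilated by the ideal of a nowhere dense closed algebraic substack.
\end{quote}

\emph{The smooth case.} We may assume that $X$ is connected. Lemma \ref{lem:key} gives a generically surjective map $G_0^{\an}\to\F$. It also gives a generically surjective map from some $G_1^{\an}$ to the kernel. By \ref{e:ext}, the composite $G_1^{\an}\to G_0^{\an}$ is algebraic. If $G$ is its cokernel, then we obtain a map $\alpha\colon G^{\an}\to\F$ that is generically bijective.

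Apply Lemma \ref{lem:key} a third time, to the annihilator of $\ker\alpha\oplus\coker\alpha$. With \ref{e:ext}, this produces a non-zero ideal $I\subseteq\Orb_X$ that annihilates both sheaves. By $(*)$, $\coker\alpha$ is algebraizable. Let $T\subseteq G$ be the subsheaf annihilated by $I$. Then $\ker\alpha\subseteq T^{\an}$, and $T^{\an}/\ker\alpha$ is algebraizable by $(*)$. So $\ker\alpha$ is algebraizable, and therefore so is $\F$.

\emph{The reduced case.} Let $\pi\colon X'\to X$ be a resolution of singularities, which is an isomorphism outside a nowhere dense closed substack with ideal $I$. Then $X'$ is cohomologically proper, and a cover of $X$ pulls back to a cover of the same dimension. By the smooth case, $\pi^*\F$ is algebraizable. By GAGA for $\pi$, so is $\pi_*\pi^*\F$.

Let $\K$, $\F'$ and $\mathcal{Q}$ be the kernel, image and cokernel of $\F\to\pi_*\pi^*\F$. Locally there is an $n$ with $I^n\mathcal{Q}=0$ and $\K\cap I^n\F=0$, by the Nullstellensatz and the Artin--Rees lemma. By Proposition \ref{prop:constant}\ref{c:qc}, one $n$ works globally. By $(*)$, $\mathcal{Q}$ is algebraizable, and hence so is $\F'$. By $(*)$ again, so is
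\[
\K\simeq\ker(\F/I^n\F\to\F'/I^n\F').
\]
Thus $\F$ is algebraizable.

\emph{The general case.} Let $N$ be the nilradical of $\Orb_X$. Each $N^k\F/N^{k+1}\F$ is a quotient of $(N^k)^{\an}\otimes\F$, so it is a moderate sheaf on $X_{\mathrm{red}}$. Now apply the reduced case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reductive}]
By Theorem \ref{thm:existence}, we must show that every coherent $\Orb_{X^{\an}}$-module $\F$ is moderate. This does not use cohomological properness. Fix an arc $\phi\colon C\to X$ based at $x$.

In the first case, let $y$ be a closed point in the closure of $\phi(c)$, and set $H=\Aut(y)$. The slice theorem gives an \'etale affine morphism $f\colon[W/H]\to X$, with $W$ affine, and a fixed point $w$ over $y$. The fiber $E$ of $f^*\F$ at $w$ is a holomorphic representation of a reductive group, so it is algebraic. The map $\Gamma(W^{\an},f^*\F)\to E$ is surjective because $W^{\an}$ is Stein. Average a linear section of it over a maximal compact subgroup of $H$. The result is $H$-equivariant, by the identity theorem. So we obtain a map $E\otimes\Orb\to f^*\F$ that is surjective on an invariant open neighborhood $\Omega$ of $w$.

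The image of $\Omega$ in $X^{\an}$ is open and contains $y$. It contains $\phi(c)$, because the Zariski and analytic closures of a constructible set agree. After replacing $C$ by an \'etale neighborhood of $c$, we can therefore lift $\phi$ to $\phi'\colon C\to[W/H]$ with $\phi'(c)\in\Omega$. The fiber of $f$ over $x$ is a finite set, so the induced map from $C\smallsetminus c$ to this fiber is constant. Thus the whole arc lifts. Since $E\otimes\Orb$ is moderate, $\F$ is moderate along the arc.

In the second case, write $X\xleftarrow{\pi}X'\xrightarrow{\rho}X_0$. Lift $x$ to $x'\in X'(\C)$. The constant lift of $\phi|_{C\smallsetminus c}$ extends over $c$, because $\pi$ is projective. This gives an arc $\phi'$ in $X'$ lifting the given one. Let $\G=(\pi^*\F)(n)$, where we twist by a $\rho$-ample line bundle. The sheaf $\rho_*\G$ is coherent, and for $n\gg0$ the map $\rho^*\rho_*\G\to\G$ is surjective at $\phi'(c)$ \cite[Theorem IV.2.1]{BS}. By the first case, $\rho_*\G$ is moderate. So $\G$ is moderate along $\phi'$, and hence $\F$ is moderate along $\phi$.
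\end{proof}

\appendix
\section{Sheaves on analytic stacks}\label{A:sheaves}
Let $X$ be a stack and $U_\bullet$ the \v{C}ech nerve of a cover, regarded as a semi-simplicial scheme. For background on $X^{\an}$, see \cite{PY}.

\subsection{Modules}
An \emph{$\Orb_{X^{\an}}$-module} $\F$ is a family of $\Orb_{W^{\an}}$-modules, indexed by the charts $W\to X$ and compatible with pullback. It is \emph{coherent} if each member is coherent, and \emph{algebraizable} if it is isomorphic to $F^{\an}$ for a coherent $\Orb_X$-module $F$. We set
\[
\RG(X^{\an},\F)=\Tot_n\RG(U_n^{\an},\F).
\]
This is independent of the cover, by Lemma \ref{lem:descent} below. We compute $\Ext$ groups and derived tensor products on the ringed space $U_\bullet^{\an}$. Since the face maps are flat, coherent modules are closed under extensions there, and their $\mathcal{E}xt$ and $\mathcal{T}or$ sheaves are coherent and computed termwise.

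If $\pi$ is proper and representable by schemes, then $(R\pi_*F)^{\an}\simeq R\pi_*F^{\an}$ for all quasi-coherent $F$. This follows from \cite[Exp.~XII, 4.2]{SGA1} on charts, by passing to filtered colimits.

\begin{lemma}\label{lem:descent}
Let $T$ be a scheme (resp.~an analytic space). Suppose given a quasi-coherent $\Orb_{T'}$-module (resp.~an $\Orb_{T'}$-module) $G_{T'}$ for each smooth $T'\to T$, with functorial pullback maps along $T$-morphisms that are isomorphisms for \'etale morphisms. If $t_\bullet\colon T_\bullet\to T$ is the \v{C}ech nerve of a smooth surjection, then $G_T\simeq\Tot_nRt_{n,*}G_{T_n}$.
\end{lemma}
\begin{proof}
The claim is \'etale local on $T$, so we may assume that $T_0\to T$ has a section. The section provides a contracting homotopy.
\end{proof}

\begin{lemma}\label{lem:bott}
Let $U_\bullet$ be the \v{C}ech nerve of an affine cover of $X$, and let $l>0$.
\begin{enumerate}
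\item\label{b:an} For every $\Orb_{X^{\an}}$-module $\F$, we have $\Tot_n\RG(U_n^{\an},\Omega^l_{U_n/X}\otimes\F)\simeq0$.
\item\label{b:alg} Let $X$ be smooth, $D\subseteq X$ a simple normal crossings divisor, $F$ a vector bundle on $X$, and $q\colon X\to S$ a morphism to a scheme. Then the complex
\[
q_{\bullet,*}(\Omega^k_{U_\bullet}(\log D)\otimes\Sym^l\Omega^1_{U_\bullet/X}\otimes F)
\]
is acyclic for all $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $U_{n,m}=U_n\times_XU_m$. For \ref{b:an}: consider $\RG(U_{n,m}^{\an},\Omega^l_{U_{n,m}/U_m}\otimes\F)$. By Lemma \ref{lem:descent} with $T=U_n^{\an}$, its totalization over $m$ is $\RG(U_n^{\an},\Omega^l_{U_n/X}\otimes\F)$. Now apply the same lemma with $T=U_m^{\an}$ and $G_{T'}=\Omega^l_{T'/T}\otimes\F$. Since $G_T=0$, the totalization over $n$ vanishes. For \ref{b:alg}: argue in the same way with the direct images on $S$ of $\Omega^k_{U_{n,m}}(\log D)\otimes\Sym^l\Omega^1_{U_{n,m}/U_m}\otimes F$.
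\end{proof}

\subsection{Sheaves of vector spaces}
For a scheme $W$, let $\Sh(W)$ be the derived $\infty$-category of sheaves of $\C$-vector spaces on $W^{\an}$. Set $\Sh(X)=\Tot_n\Sh(U_n)$, with transition functors given by inverse image. This does not depend on the cover, since smooth surjections have local analytic sections. It has a $t$-structure and a tensor product, both defined termwise.

Let $f$ be representable by schemes. The operations on locally compact spaces \cite{KS,Volpe} give functors $f_*$ and $f_!$, which are computed on charts. The functor $f_!$ satisfies base change and the projection formula, and $f_!=f_*$ if $f$ is proper. Both functors preserve bounded constructible complexes. If $f$ is smooth of relative dimension $d$, then $f_\sharp=f_![2d]$ is left adjoint to $f^*$. For the projection $p\colon X\times S\to S$, the functor $p_*$ is the totalization of the direct images from $U_n\times S$.

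Let $\F$ be a filtered colimit of coherent $\Orb_{X^{\an}}$-modules, and let $W\to X$ be a chart. On $(W\times_XU_m)^{\an}$ we have the relative de Rham complex $\Omega^\bullet_{W\times_XU_m/U_m}\otimes\F$, with differential $d\otimes1$. These differentials are compatible as $m$ varies. By Lemma \ref{lem:descent}, they descend to a complex on $W^{\an}$,
\[
\DR_W(\F)=\Omega^\bullet_{W/X}\otimes\F,
\]
whose differentials are differential operators of order at most one. It is functorial in $W$, and commutes with filtered colimits in $\F$.

\begin{proposition}\label{prop:DR}
The complexes $\DR_W(\F)$ define an object $\DR(\F)\in\Sh^{\geq0}(X)$, and there is a natural equivalence $\RG(X,\DR(\F))\simeq\RG(X^{\an},\F)$.
\end{proposition}
\begin{proof}
Let $f\colon W'\to W$ be a smooth morphism of charts. Filter the map $f^{-1}\DR_W(\F)\to\DR_{W'}(\F)$ by the number of factors coming from $\Omega^1_{W/X}$. Up to shift, the graded pieces are the maps
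\[
f^{-1}\G\to\Omega^\bullet_{W'/W}\otimes f^*\G,\qquad\G=\Omega^k_{W/X}\otimes\F.
\]
For coherent $\G$, these are quasi-isomorphisms by the relative Poincar\'e lemma \cite[I.2.23]{Deligne}. The general case follows by taking colimits. This proves the first claim. For the second, the projection $\DR_{U_\bullet}(\F)\to\F$ induces an equivalence on total cohomology, by Lemma \ref{lem:bott}\ref{b:an}.
\end{proof}

\section{Compactifications and logarithmic connections}\label{A:log}
Resolution and principalization are functorial for smooth morphisms \cite[Theorems 3.35 and 3.36]{Kollar}, so they apply to stacks.

\begin{lemma}\label{lem:compactify}
Let $V$ be a smooth connected affine scheme. Every morphism $g\colon V\to X$ to a stack factors as $V\xrightarrow{j}Y\xrightarrow{\pi}X$, where $Y$ is a smooth stack, $\pi$ is proper and representable by schemes, $j$ is a dense open immersion, and $D=Y\smallsetminus V$ is a union of smooth divisors $D_i$ crossing normally.
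\end{lemma}
\begin{proof}
The morphism $g$ is affine, and the algebra $g_*\Orb_V$ is generated by a coherent subsheaf $F$. So $V$ is a locally closed substack of $\mathbf{P}(F\oplus\Orb_X)$. Resolve the singularities of its closure, and principalize the ideal of the boundary.
\end{proof}

\begin{lemma}\label{lem:generate}
Let $W$ be a scheme and $W'\subseteq W$ a closed subset. The bounded constructible complexes on $W$ are generated, as a thick subcategory, by the objects $g_*L$ of the following form: $g\colon V\to W$ is an immersion of a smooth connected affine scheme that lies in $W'$ or misses it, and $L$ is a local system of finite rank.
\end{lemma}
\begin{proof}
Given $G\not\simeq0$, choose such a $V$ that is open in the support of $G$ and on which the cohomology sheaves of $G$ are local systems. The cone of $G\to g_*g^*G$ has smaller support. Now use noetherian induction.
\end{proof}

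Let $W$ be a smooth scheme, $D\subseteq W$ a simple normal crossings divisor, and $D'\subseteq D$ a union of components. Let $j\colon W\smallsetminus D\to W$ be the inclusion. Let $\M$ be a vector bundle on $W$ with an integrable connection that has logarithmic poles along $D$, and let $L$ be its local system of horizontal sections on $W\smallsetminus D$. We say that $\M$ is \emph{adapted to $D'$} if the residues along the components of $D'$ have no eigenvalue in $\Z_{\leq0}$, and the other residues have no eigenvalue in $\Z_{>0}$. The following is a standard consequence of Deligne's work (cf.~\cite[\S1]{EV}).

\begin{lemma}\label{lem:deligne}
Let $\M$ be adapted to $D'$, and set $\mathcal{A}=\Omega^\bullet_W(\log D)\otimes\M$.
\begin{enumerate}
\item\label{d:local} There is an equivalence $\mathcal{A}^{\an}\simeq j_*L\otimes\C_{W\smallsetminus D'}$. It is natural in $\M$, and for morphisms $f\colon W_1\to W_2$ with $f^{-1}(D_2)\subseteq D_1$ and $f^{-1}(D'_2)=D'_1$.
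\item\label{d:global} Suppose that $W$ has a smooth projective compactification $\overline{W}$ with boundary $\partial$ such that $\overline{D}+\partial$ has simple normal crossings and $\M$ extends to a connection $\overline{\M}$ with logarithmic poles along $\overline{D}+\partial$. Then $\RG(W,\mathcal{A})\simeq\RG(W^{\an},\mathcal{A}^{\an})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{d:local}: let $\mathcal{R}$ be the termwise direct image of $j^*\mathcal{A}^{\an}$. It represents $j_*L$, because $j$ is affine. We have natural maps of complexes
\[
\mathcal{A}^{\an}\leftarrow\mathcal{A}^{\an}\otimes\C_{W\smallsetminus D'}\to\mathcal{R}\otimes\C_{W\smallsetminus D'}.
\]
The second is a quasi-isomorphism by \cite[II.3.13, II.3.14]{Deligne}. For the first, we must show that the stalks of $\mathcal{A}^{\an}$ along $D'$ are acyclic. Choose local coordinates adapted to $D$, with $z_1=0$ a component of $D'$. The Lie derivative along $z_1\partial_1$ is null-homotopic, by Cartan's formula. On each term it has the form $z_1\partial_1+A(z)$, where $A|_{z_1=0}$ has the same eigenvalues as the residue. The matrices $n+A|_{z_1=0}$ are invertible for all $n\geq0$, with inverses of size $O(1/n)$. Expanding in powers of $z_1$, we see that the operator is bijective on convergent germs. So the stalk is acyclic.

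For \ref{d:global}: we have
\[
\RG(W,\mathcal{A})\simeq\varinjlim_n\RG(\overline{W},\Omega^\bullet_{\overline{W}}(\log(\overline{D}+\partial))\otimes\overline{\M}(n\partial)).
\]
For $n\gg0$, the connection $\overline{\M}(n\partial)$ is adapted to the closure $\overline{D}'$ of $D'$. Let $k\colon W\to\overline{W}$ be the inclusion. By GAGA and \ref{d:local}, the terms of the colimit eventually compute the cohomology of $k_*j_*L\otimes\C_{\overline{W}\smallsetminus\overline{D}'}$. By the local product structure of a normal crossings divisor, this complex is $k_*(j_*L\otimes\C_{W\smallsetminus D'})$. Now apply \ref{d:local} on $W$.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $Y$ be a smooth stack, $D\subseteq Y$ a simple normal crossings divisor, and $F$ a vector bundle on $Y$. Let $q\colon Y\to S$ be a cohomologically proper morphism to a scheme, and let $W_\bullet$ be the \v{C}ech nerve of an affine cover of $Y$. Then the complex $q_{\bullet,*}(\Omega^k_{W_\bullet}(\log D)\otimes F)$ has coherent cohomology sheaves for all $k$.
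\end{lemma}
\begin{proof}
Let $W\to Y$ be a chart. Since $D$ comes from $Y$, there is a natural map $\Omega^1_W(\log D)\to\Omega^1_{W/Y}$. Form its $k$th Koszul complex, placed in degrees $0,\dots,k$:
\[
K_W=\bigl[\Omega^k_W(\log D)\to\Omega^{k-1}_W(\log D)\otimes\Omega^1_{W/Y}\to\dots\to\Sym^k\Omega^1_{W/Y}\bigr].
\]
Let $f\colon W'\to W$ be a smooth morphism of charts. Locally, the two-term complex on $W'$ is the direct sum of the pullback of the one on $W$ and the identity map of $\Omega^1_{W'/W}$. Hence $f^*K_W\to K_{W'}$ is a quasi-isomorphism. The cohomology sheaves of the $K_W\otimes F$ therefore descend to coherent sheaves $\mathcal{H}^m$ on $Y$. There is a spectral sequence from $R^lq_*\mathcal{H}^m$ to the cohomology of $\Tot q_{\bullet,*}(K_{W_\bullet}\otimes F)$, so the latter is coherent. By Lemma \ref{lem:bott}\ref{b:alg}, the projection from this total complex to $q_{\bullet,*}(\Omega^k_{W_\bullet}(\log D)\otimes F)$ is a quasi-isomorphism.
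\end{proof}

\begin{thebibliography}{HLP23}
\bibitem[AHL23]{AHL} J.~Alper, J.~Hall, and D.~B.~Lim, \emph{Coherently complete algebraic stacks in positive characteristic}, arXiv:2309.01388.
\bibitem[AHR20]{AHR} J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. (2) \textbf{191} (2020), 675--738.
\bibitem[BS76]{BS} C.~B\u{a}nic\u{a} and O.~St\u{a}n\u{a}\c{s}il\u{a}, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.
\bibitem[Bot73]{Bott} R.~Bott, \emph{On the Chern--Weil homomorphism and the continuous cohomology of Lie groups}, Adv. Math. \textbf{11} (1973), 289--303.
\bibitem[CS53]{CS} H.~Cartan and J.-P.~Serre, \emph{Un th\'eor\`eme de finitude concernant les vari\'et\'es analytiques compactes}, C. R. Acad. Sci. Paris \textbf{237} (1953), 128--130.
\bibitem[Del70]{Deligne} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
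\bibitem[DG13]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.
\bibitem[EV86]{EV} H.~Esnault and E.~Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. \textbf{86} (1986), 161--194.
\bibitem[GZB15]{GZB} A.~Geraschenko and D.~Zureick-Brown, \emph{Formal GAGA for good moduli spaces}, Algebr. Geom. \textbf{2} (2015), 214--230.
\bibitem[Gro66]{GrodR} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.
\bibitem[Hal11]{Hall11} J.~Hall, \emph{Generalizing the GAGA principle}, arXiv:1101.5123.
\bibitem[Hal18]{HallGAGA} J.~Hall, \emph{GAGA theorems}, arXiv:1804.01976.
\bibitem[HL26]{HL} J.~Hall and O.~Li, \emph{Finiteness theorems for pseudo-coherent complexes on algebraic stacks}, arXiv:2609.24420.
\bibitem[HLP23]{HLP} D.~Halpern-Leistner and A.~Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. \textbf{159} (2023), 530--589.
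\bibitem[HP18]{HP} J.~Holstein and M.~Porta, \emph{Analytification of mapping stacks}, arXiv:1812.09300.
\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.
\bibitem[Kin24]{Kinjo} T.~Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.
\bibitem[Kol07]{Kollar} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. 166, Princeton Univ. Press, 2007.
\bibitem[KP19]{KP} D.~Kubrak and A.~Prikhodko, \emph{Hodge-to-de Rham degeneration for stacks}, arXiv:1910.12665.
\bibitem[Lur04]{Lurie} J.~Lurie, \emph{Tannaka duality for geometric stacks}, arXiv:math/0412266.
\bibitem[PY16]{PY} M.~Porta and T.~Y.~Yu, \emph{Higher analytic stacks and GAGA theorems}, Adv. Math. \textbf{302} (2016), 351--409.
\bibitem[Rob86]{Roberts} M.~Roberts, \emph{A note on coherent $G$-sheaves}, Math. Ann. \textbf{275} (1986), 573--582.
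\bibitem[Ser56]{GAGA} J.-P.~Serre, \emph{G\'eom\'etrie alg\'ebrique et g\'eom\'etrie analytique}, Ann. Inst. Fourier \textbf{6} (1956), 1--42.
\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem[Tot18]{Totaro} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018), 1573--1621.
\bibitem[Vol21]{Volpe} M.~Volpe, \emph{The six operations in topology}, arXiv:2110.10212.
\end{thebibliography}
\end{document}
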